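\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calW}{\mathcal{W}}
\DeclareMathOperator{\size}{size}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
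\newtheorem{definition}[equation]{Definition}

\title{Maximal rational and fewnomial modulations\\ of singular integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}
This article extends the polynomial Carleson theorem of \cite{ZK19,ZK21} to larger classes of phases.
In every dimension we replace the bound on the degree by a bound on the number of monomials, and we include the exponents in the supremum.
On the line we also admit quotients of such polynomials, in particular all rational functions of bounded degree.
The proof has three main parts.
\begin{description}
\item[Section~\ref{sec:regular}] shows that a van der Corput estimate for differences of phases implies a Carleson theorem. The admissible phases may depend on the scale and on the location.
\item[Section~\ref{sec:few}] quantifies the fact that a pole, or a monomial of high degree, cannot be cancelled by a few monomials with a different center.
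\item[Sections~\ref{sec:scales} and~\ref{sec:TT}] sort the scales of a phase into regular ones, to which Section~\ref{sec:regular} applies, and singular ones, at which Section~\ref{sec:few} gives decay.
\end{description}

\subsection{Polynomial modulations}
Let $0<\tau\leq 1$. A \emph{Calder\'on--Zygmund kernel} on $\R^{d}$ will mean a function $K$ with $\abs{K(x,y)}\lesssim\abs{x-y}^{-d}$ and
\[
\abs{K(x,y)-K(x',y)}+\abs{K(y,x)-K(y,x')}\lesssim\frac{\abs{x-x'}^{\tau}}{\abs{x-y}^{d+\tau}},
\qquad 2\abs{x-x'}\leq\abs{x-y},
\]
whose truncations to $R_{1}\leq\abs{x-y}\leq R_{2}$ define uniformly bounded operators on $L^{2}(\R^{d})$.
Write $e(t)=e^{2\pi it}$. For a set $\Theta$ of unimodular functions let
\begin{equation}\label{eq:C}
C_{K,\Theta}f(x):=\sup_{\theta\in\Theta}\ \sup_{0<R_{1}<R_{2}}
\abs[\Big]{\int_{R_{1}\leq\abs{x-y}\leq R_{2}}K(x,y)\theta(y-x)f(y)\dif y}.
\end{equation}
For linear phases, $L^{p}$ estimates go back to Carleson \cite{Car66}, Hunt \cite{Hun68}, and Sj\"olin \cite{Sjo71}.
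Stein and Wainger \cite{SW01} treated polynomial phases of bounded degree without linear terms.
Linear terms were included by Lie \cite{Lie20,Lie17} and, for all dimensions and all kernels as above, by Zorin-Kranich \cite{ZK19,ZK21}.
The latter result has been extended to doubling metric measure spaces in \cite{BDJST25} and to variational truncations in \cite{BJT26}.
In these extensions the phases are continuous, and the oscillation of their differences is controlled by metrics with a doubling property.
This excludes both poles and monomials of unbounded degree.

\subsection{Fewnomial and rational modulations}
A \emph{$k$-nomial} is a real polynomial with at most $k$ monomials, of any degree.
The scalar integral $\mathrm{p.v.}\int e(\phi(t))\dif t/t$ is uniformly bounded when $\phi$ is a rational function of bounded degree, by Folch-Gabayet and Wright \cite{FW03}, and when $\phi$ is a $k$-nomial, by Guo \cite{Guo17}.
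Ramos \cite{Ram20} has studied maximal modulations in the presence of a fixed polynomial phase, see also \cite{Rough26}.
We are not aware of earlier estimates for the supremum over either of the two full classes.

Let $\calP_{k}$ consist of the functions $e(P)$, and $\calR_{k}$ of the functions $e(P/Q)$, where $P$ and $Q\neq0$ are $k$-nomials on $\R^{d}$.
For $d=1$ let $\calB_{k}$ consist of the products
\[
U(t)=\prod_{i=1}^{k}\Big(\frac{t-a_{i}}{t-\overline{a_{i}}}\Big)^{N_{i}},\qquad a_{i}\in\C\setminus\R,\quad N_{i}\in\N=\{0,1,\dotsc\}.
\]

\begin{theorem}\label{thm:main}
Let $K$ be a Calder\'on--Zygmund kernel on $\R^{d}$ and $k\geq1$. Suppose that either
\begin{enumerate}
\item[\textup{(P)}] $d\geq1$ and $\Theta=\calP_{k}$, or
\item[\textup{(R)}] $d=1$ and $\Theta=\{U\theta: U\in\calB_{k},\ \theta\in\calR_{k}\}$.
\end{enumerate}
Then $C_{K,\Theta}$ is bounded on $L^{p}(\R^{d})$ for every $1<p<\infty$.
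Moreover, if $\abs{f}\leq\one_{F}$, then
\begin{equation}\label{eq:endpoint}
\abs{\{C_{K,\Theta}f>\lambda\}}\lesssim\lambda^{-1}\log(1/\lambda)\abs{F},\qquad 0<\lambda\leq1/2.
\end{equation}
\end{theorem}

A polynomial of degree at most $D$ in $y$ is a $\binom{d+D}{d}$-nomial in $y-x$, so case (P) contains the polynomial Carleson theorem.
That theorem is not used in the proof.
A version with variational truncations is Theorem~\ref{thm:var} below.

For $d\geq2$ we determine the homogeneous kernels that admit rational phases.
\begin{corollary}\label{cor:odd}
Let $d\geq2$, $1<p<\infty$, and $K(x,y)=\Omega(y-x)/\abs{y-x}^{d}$, where $\Omega$ is homogeneous of degree $0$ and integrable on the unit sphere.
Then $C_{K,\calR_{k}}$ is bounded on $L^{p}(\R^{d})$ for every $k$ if and only if $\Omega$ is odd.
\end{corollary}

No restriction on the kernel is needed if the denominator is a fixed function of $y$.
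\begin{theorem}\label{thm:fixed}
Let $K$ be a Calder\'on--Zygmund kernel on $\R^{d}$ and let $Q\neq0$ be a real polynomial of degree at most $D$. Then the operator
\[
f\mapsto\sup_{\deg P\leq D}\ \sup_{0<R_{1}<R_{2}}\abs[\Big]{\int_{R_{1}\leq\abs{x-y}\leq R_{2}}K(x,y)e\Big(\frac{P(y)}{Q(y)}\Big)f(y)\dif y}
\]
is bounded on $L^{p}(\R^{d})$, $1<p<\infty$, uniformly in $Q$.
\end{theorem}

The factors in $\calB_{k}$ have the following meaning.
Let $P_{+}$ be the Riesz projection. If all $a_{i}$ lie in the upper half-plane and $f\in H^{p}$, then $f-UP_{+}(\overline{U}f)$ is a partial sum of a Malmquist--Takenaka series of $f$; see \cite{Mna22} for Carleson theorems for individual series of this type.
By case (R), all such partial sums with at most $k$ distinct poles have a common majorant in $L^{p}$.
For $k=1$ this says that the Carleson--Hunt inequality holds simultaneously for all Cayley transforms of the trigonometric system.

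\subsection{Limitations}
The following examples, all for the Hilbert kernel, explain the choice of the classes.
\begin{enumerate}
\item Monomials have to be counted in the variable $y-x$.
Let $f=\one_{[0,3]}$ and $1\leq x\leq2$, and consider the phase $(y/x)^{n}$, a single monomial in $y$, on $1/n\leq\abs{x-y}\leq1/2$.
The part $y<x$ contributes $\log n+O(1)$, and the part $y>x$ contributes $O(1)$ by partial integration.
\item Rational phases cannot be replaced by algebraic ones, since $e\big(t/(4\sqrt{t^{2}+\epsilon^{2}})\big)\to i\operatorname{sgn}t$ as $\epsilon\to0$.
\item In case (R) the norm grows at least linearly in $k$.
For small $c>0$ the odd function $c\sum_{j=1}^{n}2^{-j}t/(t^{2}+4^{-j})$ takes values in $[c/4,1/4]$ on $[2^{-n},1/2]$.
\end{enumerate}
We do not determine the optimal dependence on $k$.
The estimate \eqref{eq:endpoint} is the analogue of Hunt's estimate for Fourier series. We do not prove an analogue of the recent $L\log L$ theorem \cite{OAI26} for the present classes.

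\subsection{Notation}
Cubes are half-open with sides parallel to the axes. The side length of $J$ is $\ell(J)=2^{s(J)}$, its concentric dilates are $aJ$, and $\langle f\rangle_{J}$ is the average of $f$ over $J$.
We write $J_{s}(x)$ for the dyadic cube of side length $2^{s}$ containing $x$, and $\mathbb{E}_{s}f(x)=\langle f\rangle_{J_{s}(x)}$.
The Hardy--Littlewood maximal operator is $M$.
Constants may depend on $d$, $k$, the kernel bounds, and Lebesgue exponents. They never depend on the coefficients or the exponents of a fewnomial.

\section{Discretization}
Let $\chi\geq0$ be smooth and supported in $[1/4,1]$ with $\sum_{s\in\Z}\chi(2^{-s}\cdot)=1$ on $(0,\infty)$.
Let $T_{s}$ be the operator with kernel $K_{s}(x,y)=K(x,y)\chi(2^{-s}\abs{x-y})$.
Then $K_{s}(x,\cdot)$ vanishes outside $3J_{s}(x)$, and
\begin{equation}\label{eq:Ks}
\abs{K_{s}(x,y)}\lesssim2^{-sd},\qquad\abs{K_{s}(x,y)-K_{s}(x,y')}\lesssim2^{-sd}(2^{-s}\abs{y-y'})^{\tau}.
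\end{equation}
Fix $2<\rho\leq\infty$. For a sequence $(a_{s})$ let
\[
V(a_{s}):=\sup\norm[\Big]{\Big(\sum_{s\in\calS_{i}}a_{s}\Big)_{i}}_{\ell^{\rho}},
\]
where the supremum is over families of disjoint finite intervals $\calS_{i}\subset\Z$.
This norm is dominated by the $\ell^{1}$ norm and does not increase when the sequence is restricted to an interval.
Our standing hypothesis is
\begin{equation}\label{eq:V}
\norm{V(T_{s}g)}_{q}\lesssim_{q}\norm{g}_{q},\qquad1<q<\infty.
\end{equation}
For $\rho=\infty$ it holds for every Calder\'on--Zygmund kernel, with constant $O(q)$ for $q\geq2$, by Cotlar's inequality \cite[Section I.7]{Ste93}.
For smooth homogeneous convolution kernels it holds for every $\rho>2$ \cite{CJRW00,CJRW03}.

\begin{theorem}\label{thm:var}
Assume \eqref{eq:V}. In both cases of Theorem~\ref{thm:main} the operator
\[
f\mapsto\sup_{\theta\in\Theta}V\big(T_{s}(\theta(\cdot-x)f)(x)\big)
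\]
is bounded on $L^{p}(\R^{d})$ for $1<p<\infty$.
\end{theorem}

For $\rho=\infty$ this operator dominates \eqref{eq:C} up to an error $O(Mf)$.
From now on all scales are restricted to a finite interval, on which no estimate will depend.
By continuity in the coefficients and monotone convergence we may also restrict $\theta$ to a finite set.

We will use two classical facts.
If $u$ is real and $u'$ is monotone with $\abs{u'}\geq\lambda$ on an interval, then the integral of $e(u)$ over that interval is $O(1/\lambda)$ \cite[Section VIII.1]{Ste93}. We call this the first derivative test.
If $P\neq0$ is a polynomial of degree at most $D$ and $J$ is a cube, then
\begin{equation}\label{eq:sublevel}
\abs{\{y\in J:\abs{P(y)}\leq\epsilon\sup\nolimits_{J}\abs{P}\}}\lesssim_{D}\epsilon^{1/D}\abs{J},
\end{equation}
see \cite[Section 2]{SW01}.

\section{Regular phases}\label{sec:regular}
\begin{definition}\label{def:system}
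A \emph{system of phases} assigns to every cube $Q$ a set $\Phi(Q)$ of real $C^{1}$ functions on $Q$.
We require that restriction maps $\Phi(Q)$ into $\Phi(Q')$ whenever $Q'\subset Q$, and that for some $\delta>0$
\begin{equation}\label{eq:vdC}
\abs[\Big]{\int_{E}e(\phi-\psi)}\lesssim\abs{Q}\big(\ell(Q)\norm{\nabla(\phi-\psi)}_{L^{\infty}(Q)}\big)^{-\delta}
\end{equation}
for all cubes $E\subset Q$ and all $\phi,\psi\in\Phi(Q)$.
\end{definition}

The objective of this section is the following criterion.
\begin{theorem}\label{thm:regular}
Assume \eqref{eq:V}. For every system of phases the operator
\[
\calC f(x):=\sup_{\sigma}\ \sup_{\phi\in\Phi(7J_{\sigma}(x))}V\big(\one_{s\leq\sigma}T_{s}(e(\phi)f)(x)\big)
\]
is bounded on $L^{p}(\R^{d})$ for $1<p<\infty$.
\end{theorem}

As in Carleson's original proof, we select phases according to the function $f$ alone and apply Calder\'on--Zygmund theory to each selected modulate.
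This scheme has recently been used in \cite{FK26,CZ26}.

By Marcinkiewicz interpolation it suffices to show $\norm{\calC f}_{p}\lesssim\abs{F}^{1/p}$ for $\abs{f}\leq\one_{F}$ with $F$ bounded. We fix such a function.
For a dyadic cube $J$ let
\[
\size(J,g):=\sup_{l\geq0}2^{-l\tau/2}\langle\abs{\mathbb{E}_{s(J)-l}g}\rangle_{3J}\leq\langle\abs{g}\rangle_{3J}.
\]
Expanding $g$ in martingale differences and using \eqref{eq:Ks} we obtain
\begin{equation}\label{eq:single}
\abs{T_{s}g(x)}\lesssim\size(J_{s}(x),g).
\end{equation}

\subsection{Tree selection}
A \emph{pair} $(J,\phi)$ consists of a dyadic cube $J$ and a phase $\phi\in\Phi(7J)$. Its size is $\size(J,e(\phi)f)\leq1$.
For $r\in2^{-\N}$ let $\Lambda_{r}=(C_{0}/r)^{C_{0}}$ with a large constant $C_{0}$.
We say that $(J,\phi)$ is \emph{$r$-attached} to a pair $(I,\psi)$ if
\[
\ell(J)\leq\ell(I),\qquad J\subset5I,\qquad\ell(J)\norm{\nabla(\phi-\psi)}_{L^{\infty}(3J)}\leq\Lambda_{r}.
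\]
This property passes from $J$ to its dyadic subcubes.
Note that $\ell(J)\leq\ell(I)$ and $3J\cap3I\neq\emptyset$ imply $J\subset5I$ and $3J\subset7I$.

\begin{lemma}\label{lem:selection}
There is a finite family $\calT_{r}$ of pairs of size $>r$ such that every pair of size $>r$ is $r$-attached to a member of $\calT_{r}$ and
\begin{equation}\label{eq:count}
\sum_{(I,\psi)\in\calT_{r}}\abs{I}\lesssim r^{-2}\abs{F}.
\end{equation}
\end{lemma}
\begin{proof}
Let $N=\lceil C_{1}r^{-2}\rceil$. The selection proceeds in rounds, each associated to a set $\Omega$, beginning with $\Omega=\R^{d}$.
In one round we consider the pairs of size $>r$ with $3J\subset\Omega$ in order of decreasing $\ell(J)$.
We keep selecting pairs $(J,\phi)$ subject to two conditions on the pairs $(I,\psi)$ selected earlier in this round: $(J,\phi)$ is $r$-attached to none of them, and fewer than $N$ of them satisfy $3I\cap3J\neq\emptyset$.
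Only finitely many cubes occur, each at most $N$ times.

For each selected pair $t=(I,\psi)$ the definition of size provides a function $b_{t}$ with $\abs{b_{t}}\leq\one_{3I}$ and $\int b_{t}e(\psi)f\geq r\abs{I}$ that is constant on dyadic cubes of some side length $\geq r^{2/\tau}\ell(I)$.
Suppose that $t'=(J,\phi)$ is selected after $t$ and $3J\cap3I\neq\emptyset$.
Then $\phi,\psi\in\Phi(3J)$, and $3J$ splits into $O(r^{-2d/\tau})$ cubes on which $b_{t'}\overline{b_{t}}$ is constant. By \eqref{eq:vdC},
\[
\abs[\Big]{\int b_{t'}\overline{b_{t}}\,e(\phi-\psi)}\lesssim r^{-2d/\tau}\Lambda_{r}^{-\delta}\abs{J}.
\]
If $C_{0}$ is large in terms of $C_{1}$, then the left-hand side is at most $\abs{J}/N$.
For each $t'$ there are fewer than $N$ such $t$, so $\norm{\sum_{t}b_{t}e(\psi)}_{2}^{2}\lesssim\sum_{t}\abs{I}$.
Pairing with $f\one_{\Omega}$ gives
\[
\sum_{t}\abs{I}\lesssim r^{-2}\abs{F\cap\Omega}
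\]
with a constant independent of $C_{1}$.

If a pair considered in this round remains unattached, then $3J\subset\Omega':=\{\sum_{t}\one_{7I}\geq N\}$.
For large $C_{1}$ we have $\abs{\Omega'}\leq\abs{F\cap\Omega}/2$, and we start a new round with $\Omega'$.
The process stops because the scales are bounded below. Summing a geometric series gives \eqref{eq:count}.
\end{proof}

\subsection{Tree estimate}
Fix $t=(I,\psi)\in\calT_{r}$ and let $g=e(\psi)f\one_{7I}$.
The \emph{tree} of $t$ consists of the dyadic cubes $J\subset5I$ with $\ell(J)\leq\ell(I)/4$ such that $\size(J',g)\leq2r$ for every dyadic $J'\supseteq J$ with $\ell(J')\leq\ell(I)/4$.
Let
\[
Y_{t}(x):=V\big(\one_{\{J_{s}(x)\text{ is in the tree of }t\}}T_{s}g(x)\big).
\]

\begin{lemma}\label{lem:tree}
For $2\leq q<\infty$ we have $\norm{Y_{t}}_{q}\lesssim_{q}r\abs{I}^{1/q}$. For $\rho=\infty$ the constant is $O(q)$.
\end{lemma}
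\begin{proof}
Let $\calG$ consist of the dyadic cubes $Q\subset3J$ with $\ell(Q)=\ell(J)$, where $J$ ranges over the tree.
This family contains the ancestors of its members up to side length $\ell(I)/4$.
Let $\calW$ consist of those children of members of $\calG$ that are not in $\calG$.
The cubes in $\calW$ are disjoint and contained in $7I$, and for each $J$ in the tree $3J$ is a union of cubes in $\calW$ that are smaller than $J$.
For $Q\in\calW$ and $l\geq0$ we have
\[
\langle\abs{\mathbb{E}_{s(Q)-l}g}\rangle_{Q}\lesssim2^{l\tau/2}r.
\]
In particular, $\tilde g:=\sum_{Q\in\calW}\langle g\rangle_{Q}\one_{Q}$ satisfies $\abs{\tilde g}\lesssim r\one_{7I}$.
The scales that contribute to $Y_{t}(x)$ form an interval, so the contribution of $\tilde g$ is handled by \eqref{eq:V}.

If $J_{s}(x)$ is in the tree, then expanding $g-\tilde g$ in martingale differences on each $Q$ gives
\[
\abs{T_{s}(g-\tilde g)(x)}\lesssim r2^{-sd}\sum_{Q\in\calW,\ Q\subset3J_{s}(x)}(2^{-s}\ell(Q))^{\tau}\abs{Q}.
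\]
We sum over these $s$ and integrate against a function $h\geq0$. The result is at most a constant times
\[
r\sum_{Q\in\calW}\abs{Q}\inf_{Q}Mh\leq r\int_{7I}Mh\lesssim qr\abs{I}^{1/q}\norm{h}_{q'}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:regular}}
We first show the pointwise estimate
\begin{equation}\label{eq:pointwise}
\calC f(x)\lesssim\sum_{r\in2^{-\N},\ r\lesssim Mf(x)}\Big(r\log(e/r)+\max_{t\in\calT_{r}}Y_{t}(x)\Big).
\end{equation}
Fix $x$, $\sigma$, and $\phi\in\Phi(7J_{\sigma}(x))$, and abbreviate $J_{s}=J_{s}(x)$.
For $s\leq\sigma$ let $r_{s}$ be the largest $r$ such that $(J_{s},\phi)$ is $r$-attached to a member of $\calT_{r}$, or $0$ if there is none.
Then $r_{s}$ is monotone in $s$, and by Lemma~\ref{lem:selection} the size of $(J_{s},\phi)$ is at most $2r_{s}$.
In particular, scales with $r_{s}=0$ do not contribute.

Suppose that $\{s:r_{s}=r\}=[s_{*},s^{*}]$ with $r>0$, and let $(J_{s^{*}},\phi)$ be $r$-attached to $t=(I,\psi)\in\calT_{r}$.
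Since $x\in5I$, we have $r\lesssim Mf(x)$. Moreover,
\begin{equation}\label{eq:flat}
2^{s}\norm{\nabla(\phi-\psi)}_{L^{\infty}(3J_{s})}\leq2^{s-s^{*}}\Lambda_{r},\qquad s\leq s^{*}.
\end{equation}
Let $L=\lceil\log_{2}(\Lambda_{r}/r)\rceil+2$. We claim that $J_{s}$ is in the tree of $t$ for $s_{*}<s\leq s^{*}-L$.
Otherwise there is $J'\supseteq J_{s}$ with $\ell(J')\leq\ell(I)/4$ and $\size(J',e(\psi)f)>2r$.
Since $7J'\subset7I$, this is the size of the pair $(J',\psi)$, which is therefore $2r$-attached to a member of $\calT_{2r}$.
By \eqref{eq:flat} and $\Lambda_{2r}/2+r\leq\Lambda_{2r}$, the pair $(J_{s-1},\phi)$ is $2r$-attached to the same member.
This contradicts $r_{s-1}=r$.

For $s_{*}<s\leq s^{*}-L$ we replace $\phi$ by $\psi+\phi(x)-\psi(x)$.
By \eqref{eq:flat} the errors sum to $O(r)$, and by the claim the resulting sequence has $V$ norm at most $Y_{t}(x)$.
Each of the other $O(\log(e/r))$ scales in $[s_{*},s^{*}]$ contributes $O(r)$ by \eqref{eq:single}.
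This proves \eqref{eq:pointwise}.

Choose $\epsilon>0$ with $(1-\epsilon)p>1$ and let $Z_{r}=\max_{t\in\calT_{r}}Y_{t}\one_{Y_{t}>r^{1-\epsilon}}$.
Then \eqref{eq:pointwise} gives $\calC f\lesssim(Mf)^{1-\epsilon}+\sum_{r}Z_{r}$, and the first term has $L^{p}$ norm $O(\abs{F}^{1/p})$.
For $q\geq\max(p,3/\epsilon)$, Lemma~\ref{lem:tree} and \eqref{eq:count} give
\[
\norm{Z_{r}}_{p}^{p}\leq r^{-(1-\epsilon)(q-p)}\sum_{t\in\calT_{r}}\norm{Y_{t}}_{q}^{q}\lesssim r^{\epsilon q-2}\abs{F}\leq r\abs{F}.
\]
Summing the $L^{p}$ norms over $r$ completes the proof.\qed

\subsection{Phases with rational gradient}
Let $\Phi_{D}(Q)$ be the set of real functions $\phi$ on $Q$ with $\nabla\phi=A/B$, where $B$ and the components of $A$ are real polynomials of degree at most $D$ and $0<\sup_{Q}\abs{B}\leq2\inf_{Q}\abs{B}$.

\begin{lemma}\label{lem:system}
$\Phi_{D}$ is a system of phases.
\end{lemma}
\begin{proof}
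By scaling let $\ell(Q)=1$. Let $u$ be a difference of two members of $\Phi_{D}(Q)$, and choose $i$ such that $\lambda=\sup_{Q}\abs{\partial_{i}u}$ is maximal.
The function $\partial_{i}u$ is a quotient of polynomials of degree at most $2D$, and its denominator varies by a factor of at most $4$ on $Q$.
By \eqref{eq:sublevel} the set where $\abs{\partial_{i}u}\leq\lambda^{1/2}$ has measure $O(\lambda^{-1/(4D)})$.
Its complement meets each line in the $i$-th direction in $O(1)$ intervals on which $\partial_{i}u$ is monotone.
The first derivative test now gives \eqref{eq:vdC}.
\end{proof}

\section{Fewnomials with different centers}\label{sec:few}
In this section all functions are real and of one variable, all exponents are integers, and $0<\eta\leq1/2$.
A \emph{short sum} is a linear combination of boundedly many functions $t^{a}(t+h)^{b}$.
We only consider intervals that contain neither $0$ nor $-h$.
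Constants depend only on the number of terms.

\subsection{Zeros and derivatives}
The following lemma is a standard application of Rolle's theorem, cf.\ \cite{Kho91}.
\begin{lemma}\label{lem:rolle}
Let $H$ be a short sum and $E$ an interval.
\begin{enumerate}
\item[\textup{(i)}] Either $H$ vanishes identically on $E$, or it has $O(1)$ zeros there.
\item[\textup{(ii)}] For each $l_{0}$ there is an interval $E'\subset E$ with $\abs{E'}\gtrsim_{l_{0}}\abs{E}$ on which $\abs{H^{(l)}}\lesssim_{l_{0}}\abs{E}^{-l}\sup_{E}\abs{H}$ for all $l\leq l_{0}$.
\item[\textup{(iii)}] Let $\abs{E}\leq2$, let $u$ be smooth on $E$, and let $u'$ be a quotient of short sums.
Suppose that $E$ has no subinterval of length $\eta$ on which $\abs{u'}\leq1/\eta$.
Then $\abs{\int_{E}a\,e(u)}\lesssim\eta^{\tau/2}\norm{a}_{C^{\tau}}$ for every complex-valued $a$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We induct on the number of terms, allowing polynomial coefficients of bounded degree.
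Divide by the factor $t^{a}(t+h)^{b}$ of the last term and differentiate until this term disappears.
The result has the same form with fewer terms. If it vanishes identically, then the function we differentiated is a polynomial of bounded degree. Otherwise Rolle's theorem and the inductive hypothesis apply.

(ii) By (i) there is a subinterval of length $\gtrsim\abs{E}$ on which $H'$ is monotone and does not change sign.
On the half of it where $\abs{H'}$ is smaller we have $\abs{H'}\lesssim\abs{E}^{-1}\sup_{E}\abs{H}$. Now iterate.

(iii) By (i) the set $\{\abs{u'}\leq1/\eta\}$ has $O(1)$ components, hence measure $O(\eta)$.
Its complement consists of $O(1)$ intervals on which $u'$ is monotone.
Therefore the integral of $e(u)$ over any subinterval is $O(\eta)$.
It remains to replace $a$ by constants on intervals of length $\eta^{1/2}$.
\end{proof}

If $H=\sum_{\nu}c_{\nu}t^{\nu}$ has boundedly many terms, then
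$c_{\nu}=\prod_{\nu'\neq\nu}\big(1-\frac{t\partial_{t}}{\nu'-\nu}\big)(t^{-\nu}H)$, where $\nu'$ ranges over the exponents that occur.
Thus Lemma~\ref{lem:rolle}(ii), applied to $t^{-\nu}H$, gives
\begin{equation}\label{eq:one-center}
\abs{c_{\nu}}\inf_{E}\abs{t}^{\nu}\lesssim\abs{E}^{-C}\sup_{E}\abs{H},\qquad E\subset[-1,1].
\end{equation}

\begin{corollary}\label{cor:sublevel}
If a $k$-nomial $q$ on $\R^{d}$ contains the monomial $ct^{\beta}$, then $\abs{q}\geq\abs{c}\eta^{C+\abs{\beta}}$ on $[-1,1]^{d}$ outside a set of measure $O(\eta)$.
\end{corollary}
\begin{proof}
For $d=1$ the exceptional part of $\{\eta\leq\abs{t}\leq1\}$ has $O(1)$ components, and by \eqref{eq:one-center} each is shorter than $\eta$ if $C$ is large.
The general case follows by induction and Fubini's theorem, since the coefficient of $t_{1}^{\beta_{1}}$ is a $k$-nomial in the other variables.
\end{proof}

\subsection{Rigid exponents}
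A polynomial that has few terms in two different expansions has bounded degree, see e.g.\ \cite{LS96}.
We need a quantitative form of this fact with no dependence on the other exponents that occur, and with no upper bound on the distance between the centers.
Call $n\in\Z$ \emph{$m$-rigid} if $n<0$ or $n\geq(m+1)^{3}$.

\begin{lemma}\label{lem:rigid}
Let $F=\sum_{\nu}a_{\nu}t^{\nu}$ and $G=\sum_{\mu}b_{\mu}(t+h)^{\mu}$ have at most $m$ terms each.
Let $\abs{h}\geq\eta$ and let $E\subset\{\eta\leq\abs{t}\leq1\}$ be an interval of length $\eta$.
Then for every $m$-rigid $n$
\[
\abs{a_{n}}\inf_{E}\abs{t}^{n}\lesssim(\abs{n}/\eta)^{C}\sup_{E}\abs{F+G}.
\]
\end{lemma}
\begin{proof}
Consider the commuting operators
\[
L_{\mu}=\frac{(t+h)\partial_{t}-\mu}{\abs{h}+\abs{\mu}},
\]
and let $L$ be their product over the exponents of $G$.
Then $LG=0$, and $L$ has order at most $m$ and coefficients $O(\eta^{-m})$ on $E$.
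The function $LF$, and every function obtained by applying only some of the factors to $F$, has at most $m'=m(m+1)$ terms.
By Lemma~\ref{lem:rolle}(ii) and \eqref{eq:one-center}, the coefficients $c_{\nu}$ of $LF=L(F+G)$ satisfy
\begin{equation}\label{eq:LF}
\abs{c_{\nu}}\inf_{E}\abs{t}^{\nu}\lesssim\eta^{-C}\sup_{E}\abs{F+G}.
\end{equation}

We invert one factor at a time.
Suppose that $L_{\mu}\sum_{\nu}u_{\nu}t^{\nu}=\sum_{\nu}v_{\nu}t^{\nu}$, where at most $m'$ of the $u_{\nu}$ are non-zero, so that
\[
(\abs{h}+\abs{\mu})v_{\nu}=(\nu-\mu)u_{\nu}+h(\nu+1)u_{\nu+1}.
\]
Let $l<0$ or $l\geq m'$, and put $N=\abs{l}+m'$. We claim that
\begin{equation}\label{eq:invert}
\abs{u_{l}}\lesssim(N/\eta)^{C}\abs{v_{\nu}}\quad\text{for some $\nu$ with $\abs{\nu-l}\leq m'$, and $\nu<0$ if $l<0$.}
\end{equation}
If $\abs{\mu}\geq\max(\abs{h},2N)$, then $\abs{\nu-\mu}\geq(\abs{h}+\abs{\mu})/4$ for $\abs{\nu}\leq N$, and hence
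\[
\abs{u_{\nu}}\leq4\abs{v_{\nu}}+4\abs{\nu+1}\abs{u_{\nu+1}}.
\]
We iterate this upwards from $\nu=l$.
Within $m'$ steps we reach a vanishing coefficient, and if $l<0$ the iteration ends at $\nu=-1$ at the latest.
In the other case $\abs{h}+\abs{\mu}+N\lesssim N\abs{h}/\eta$, so for $0<\abs{\nu}\leq N$
\[
\abs{u_{\nu}}\lesssim(N/\eta)(\abs{v_{\nu-1}}+\abs{u_{\nu-1}}).
\]
We iterate this downwards from $\nu=l$. Within $m'$ steps we reach a vanishing coefficient, without using $\nu=0$.
This proves \eqref{eq:invert}.

Since $(m+1)^{3}\geq mm'$, we can apply \eqref{eq:invert} to each factor of $L$ in turn, beginning with $l=n$.
We obtain $\abs{a_{n}}\lesssim(\abs{n}/\eta)^{C}\abs{c_{\nu}}$ for some $\nu=n+O(1)$, and conclude by \eqref{eq:LF}.
\end{proof}

For quotients we need a relative estimate without loss in $n$.
\begin{lemma}\label{lem:relative}
Let $G$, $h$, $E$, and $n$ be as in Lemma~\ref{lem:rigid}.
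Let $B$ be a polynomial of degree less than $m$ with $B(0)=1$ and $1/2\leq B\leq2$ on $E$. Then
\[
\epsilon:=\sup_{E}\abs{B+t^{-n}G}\gtrsim\eta^{C}.
\]
\end{lemma}
\begin{proof}
We may assume $\epsilon\leq1/4$, so that $1/4\leq\abs{t^{-n}G}\leq3$ on $E$. We claim that $\abs{n}\lesssim\eta^{-3}$.

On the half of $E$ that is further from $-h$ we have $\abs{t+h}\sim\varrho$ for some $\eta\lesssim\varrho\leq1+\abs{h}$.
There we use the variable $v=\log\abs{t+h}$, which ranges over an interval of length $\sim\eta/\varrho$.
Let $v_{0},\dotsc,v_{2m}$ be equally spaced points that span this interval.
As a function of $v$, $G$ is a linear combination of $m$ exponentials, so
\begin{equation}\label{eq:hankel}
\det\big(G(v_{i+l})\big)_{i,l=0}^{m}=0.
\end{equation}
On the other hand $\abs{G}\sim e^{w}$, where $w=n\log\abs{t}$ satisfies $\partial_{v}^{2}w=-nh(t+h)/t^{2}$.
Hence all second differences of the sequence $w(v_{i})$ have the same sign, and their moduli are $\gtrsim\abs{nh}\eta^{2}/\varrho\gtrsim\abs{n}\eta^{3}$.
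Removing an adjacent inversion from a permutation $\pi$ changes $\sum_{i}w(v_{i+\pi(i)})$ by a non-empty sum of these second differences.
Therefore, in the expansion of \eqref{eq:hankel}, either the identity or the order reversing permutation contributes a term that exceeds every other term by a factor $\gtrsim\exp(c\abs{n}\eta^{3})$.
This proves the claim.

It follows that $\abs{t}^{n}$ varies by a bounded factor on a subinterval of $E$ of length $\eta^{4}$.
Lemma~\ref{lem:rigid} on this subinterval, with $F=t^{n}B$ and with $\eta^{4}$ in place of $\eta$, gives $1\lesssim\eta^{-C}\epsilon$.
\end{proof}

\section{Decomposition of scales}\label{sec:scales}
In case (R) every $\theta=Ue(P/Q)\in\Theta$ satisfies
\begin{equation}\label{eq:logder}
\frac{\theta'}{2\pi i\theta}=\frac{G_{1}}{G_{2}},\qquad G_{2}=Q^{2}\prod_{i}(t-a_{i})(t-\overline{a_{i}}),
\end{equation}
where $G_{1}$ and $G_{2}$ are $k'$-nomials with $k'=k'(k)$.
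Let $j_{0}$ be a large constant.

\begin{definition}\label{def:singular}
A scale $s$ is \emph{singular of order $j\geq j_{0}$} for $\theta\in\Theta$ if $\theta(2^{s}t)=e(\phi(t))$ for $1/4\leq\abs{t}\leq1$, where $\phi$ has the following form.
\begin{enumerate}
\item[(P)] $\phi$ is a $k$-nomial containing a monomial $ct^{\alpha}$ with $\max_{i}\alpha_{i}>(k+1)^{3}$ and $\abs{c}\geq2^{j\abs{\alpha}}$.
\item[(R)] For $1/4\leq\abs{t}\leq1$ we have
\begin{equation}\label{eq:singular}
\phi'=\frac{G_{1}}{G_{2}}=\frac{A}{B}+ct^{n}(1+O(2^{-j})),\qquad G_{2},B=1+O(2^{-j}),\qquad\abs{ct^{n}}\gtrsim2^{j}.
\end{equation}
Here $G_{1},G_{2}$ are Laurent polynomials with at most $k'$ terms, $A,B$ are polynomials of degree at most $2D$ for some $D=O(1)$, $B(0)=1$, and $n$ is $m(D)$-rigid, where $m(D):=2k'(2D+1)$. All coefficients are real.
\end{enumerate}
\end{definition}

The next proposition is based on the splitting into ranges with a dominant monomial that is used in \cite{FW03,Guo17}.
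\begin{proposition}\label{prop:scales}
There is $D_{*}=O(1)$ such that for every $\theta\in\Theta$ the set of scales can be partitioned into
\begin{enumerate}
\item[\textup{(a)}] $O(1)$ exceptional scales,
\item[\textup{(b)}] for each $j\geq j_{0}$, $O(1)$ scales that are singular of order $j$, and
\item[\textup{(c)}] $O(1)$ intervals $\calS$, for each of which there is $\psi\in\Phi_{D_{*}}([-2^{\sigma+2},2^{\sigma+2})^{d})$, $\sigma=\max\calS$, with
\[
\sum_{s\in\calS}\ \sup_{2^{s-2}\leq\abs{t}\leq2^{s}}\abs{\theta(t)-e(\psi(t))}\lesssim1.
\]
\end{enumerate}
\end{proposition}
\begin{proof}[Proof in case \textup{(P)}]
Let $\theta=e(\sum_{\alpha}c_{\alpha}t^{\alpha})$. Call a monomial high if $\max_{i}\alpha_{i}>(k+1)^{3}$, and let $\psi$ be the sum of the other monomials.
Let $s_{0}$ be the minimum of $-\abs{\alpha}^{-1}\log_{2}\abs{c_{\alpha}}$ over the high monomials, or $\infty$ if there are none.
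For $s<s_{0}$ the sum of the high monomials is at most $k2^{s-s_{0}}$ on $\abs{t}\leq2^{s}$, so these scales form an interval as in (c).
Every scale $s\geq s_{0}+j_{0}$ is singular of order $\lfloor s-s_{0}\rfloor$.
\end{proof}

\begin{proof}[Proof in case \textup{(R)}]
We will mark $O(1)$ points on the axis of the variable $\log_{2}\abs{t}$, including the ends of our interval of scales.
The integer part of the distance from $s$ to the set of all marked points will be denoted by $j=j(s)$.
Each value of $j$ is taken $O(1)$ times, and the scales with $j<j_{0}$ are exceptional.
All estimates below hold on the complex annuli $2^{s-2}\leq\abs{t}\leq2^{s}$ with $j\geq j_{0}$.

First mark the points at which two terms of the polynomial $G_{2}$ in \eqref{eq:logder} have equal modulus.
Fix a range between consecutive marked points, and divide $G_{1}$ and $G_{2}$ by the term of $G_{2}$ that is largest in this range.
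Since distinct exponents differ by at least $1$, the constant term of $G_{2}$ is now $1$ and each other term is $O(2^{-j})$.

Let $D_{1}=1$ and $D_{i+1}=3D_{i}+(m(D_{i})+1)^{3}$.
For some $i\leq2k'+1$ no exponent of $G_{1}$ or $G_{2}$ has modulus in $(D_{i},D_{i+1}]$. Put $D=D_{i}$.
Let $H_{1}$ and $H_{2}$ be the parts of $G_{1}$ and $G_{2}$ with exponents in $[-D,D]$. Then
\[
\frac{G_{1}}{G_{2}}=\frac{H_{1}}{H_{2}}+\frac{Z}{G_{2}H_{2}},\qquad Z=(G_{1}-H_{1})H_{2}-H_{1}(G_{2}-H_{2}),
\]
and all exponents of $Z$ have modulus greater than $2D+(m(D)+1)^{3}$.

Since $H_{2}=1+O(2^{-j})$, every zero $a$ of the polynomial $t^{D}H_{2}$ lies either inside all our annuli, with $\abs{a/t}\lesssim2^{-j}$, or outside all of them, with $\abs{t/a}\lesssim2^{-j}$.
Let $B_{1}=\prod(t-a)$ over the inner zeros, $\nu=\deg B_{1}$, and $B=\prod(1-t/a)$ over the outer zeros.
Partial fractions give
\[
\frac{H_{1}}{H_{2}}=\frac{A}{B}+\frac{A_{1}}{B_{1}},\qquad\deg A,\ \deg B,\ \nu\leq2D,\quad\deg A_{1}<\nu,
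\]
with real polynomials. We have $B_{1}=t^{\nu}(1+O(2^{-j}))$, and $B=1+O(2^{-j})$ on the whole disc $\abs{t}\leq2^{s+2}$.

The Laurent polynomial $W=t^{-\nu}A_{1}+Z$ has $O(1)$ terms. Its two summands have no exponent in common, and all its exponents are $m(D)$-rigid.
Mark the points at which two terms of $W$ have equal modulus, and those at which a non-constant term of $tW$ has modulus $1$.
This completes the marking.
Let $\calS$ be the interval of non-exceptional scales between two consecutive marked points in our range.
If $ct^{n}$ is the largest term of $W$ there, with $c=0$ in case $W=0$, then
\begin{equation}\label{eq:dominant}
\frac{G_{1}}{G_{2}}-\frac{A}{B}=ct^{n}(1+O(2^{-j})).
\end{equation}

On the union of the annuli with $s\in\calS$ the function $G_{2}$ has no zeros, and $U$ has winding number $0$ because $\abs{a_{i}}=\abs{\overline{a_{i}}}$.
Thus $\theta=e(\phi)$ there with a single-valued holomorphic function $\phi$.
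With $\psi(t)=\int_{0}^{t}A/B$, the left-hand side of \eqref{eq:dominant} equals $(\phi-\psi)'$, so its integral over a circle vanishes.
This rules out $n=-1$ unless $c=0$.
By the choice of the marked points, one of the following two cases occurs.

If $\abs{ct^{n+1}}\gtrsim2^{j}$ for all $s\in\calS$, then after rescaling \eqref{eq:dominant} shows that each $s\in\calS$ is singular of order $j(s)$.

If $\abs{ct^{n+1}}\lesssim2^{-j}$ for all $s\in\calS$, then let $t_{0}>0$ be a point in the union of the annuli at which $\abs{ct^{n+1}}$ is minimal.
Integrating \eqref{eq:dominant} from $t_{0}$ along a circle and then along a ray, we obtain $\phi-\psi=(\phi-\psi)(t_{0})+O(2^{-j})$.
The constant $(\phi-\psi)(t_{0})$ is real. After adding it to $\psi$ we obtain (c).
\end{proof}

\section{Estimates for singular scales}\label{sec:TT}
In this section we use the $TT^{*}$ method of Stein and Wainger \cite{SW01}. Let
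\[
S_{j}f(x):=\sup\{\abs{T_{s}(\theta(\cdot-x)f)(x)}:\theta\in\Theta,\ s\text{ is singular of order $j$ for }\theta\}.
\]
\begin{proposition}\label{prop:singular}
We have $S_{j}f\lesssim Mf$, and $\norm{S_{j}f}_{p}\lesssim2^{-c_{p}j}\norm{f}_{p}$ for $1<p<\infty$ with $c_{p}>0$.
\end{proposition}
\begin{proof}
The first claim follows from \eqref{eq:Ks}. By interpolation it remains to consider $p=2$ and large $j$.
Linearize the supremum by measurable choices $\theta_{x}$ and $s(x)$.
The composition of the linearized operator with its adjoint has the kernel
\[
\mathcal{K}(x,x')=\int K_{s(x)}(x,y)\overline{K_{s(x')}(x',y)}\,\theta_{x}(y-x)\overline{\theta_{x'}(y-x')}\dif y.
\]
By symmetry we consider $s':=s(x')\leq s:=s(x)$.
Then $\abs{\mathcal{K}(x,x')}\lesssim2^{-sd}\one_{\abs{x-x'}\leq2^{s+1}}$.
Let $\eta=2^{-\gamma j}$ with a small constant $\gamma>0$. We claim that
\begin{equation}\label{eq:TT}
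\min_{i}\abs{x_{i}-x_{i}'}\geq\eta2^{s}\implies\abs{\mathcal{K}(x,x')}\lesssim\eta^{\tau/2}2^{-sd}.
\end{equation}
Assuming this, H\"older's inequality gives
\[
\int_{s(x')\leq s(x)}\abs{\mathcal{K}(x,x')g(x')}\dif x'\lesssim\eta^{\tau/2}Mg(x)+\eta^{1/3}\big(M\abs{g}^{3/2}(x)\big)^{2/3},
\]
and the proposition follows from the maximal inequality.

To show \eqref{eq:TT}, substitute $y=x'+2^{s'}t$ and put $h=2^{-s'}(x'-x)$, so that $\abs{h_{i}}\geq\eta$ for all $i$. Then
\[
\mathcal{K}(x,x')=2^{-sd}\int a(t)e(-u(t))\dif t,\qquad u(t)=\phi(t)-\tilde\phi(t+h).
\]
Here $\phi$ is the phase associated to $(\theta_{x'},s')$ in Definition~\ref{def:singular}, and $\tilde\phi$ is a dilate of the phase associated to $(\theta_{x},s)$.
The amplitude satisfies $\norm{a}_{C^{\tau}}\lesssim1$ and is supported in the intersection of the two annuli on which these phases are described.

\emph{Case} (P).
We may assume that the distinguished monomial $ct^{\alpha}$ of $\phi$ has $\alpha_{1}>(k+1)^{3}$.
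Let $q(t_{2},\dotsc,t_{d})$ be the coefficient of $t_{1}^{\alpha_{1}}$ in $\phi$.
By Corollary~\ref{cor:sublevel}, at the cost of an error $O(\eta)$ we may restrict the integral to $\abs{t_{1}}\geq\eta$ and $\abs{q}\geq2^{j\abs{\alpha}}\eta^{C+\abs{\alpha}}$.
Fix such $t_{2},\dotsc,t_{d}$, and suppose that $\abs{\partial_{1}u}\leq1/\eta$ on a $t_{1}$-interval of length $\eta$ that avoids $-h_{1}$.
Lemma~\ref{lem:rigid} with $F=\partial_{1}\phi$, $m=k$, and $n=\alpha_{1}-1$ gives
\[
\abs{q}\eta^{\alpha_{1}}\lesssim(\alpha_{1}/\eta)^{C},\qquad\text{and hence}\qquad2^{j\abs{\alpha}}\leq\eta^{-C'\abs{\alpha}}.
\]
This is false if $\gamma<1/C'$. Thus Lemma~\ref{lem:rolle}(iii) applies on each side of $-h_{1}$ and gives \eqref{eq:TT}.

\emph{Case} (R).
The intersection of the two annuli consists of $O(1)$ intervals. Suppose that $\abs{u'}\leq1/\eta$ on a subinterval $E$ of length $\eta$.
We use the second representation in \eqref{eq:singular} for $\phi'$ and the first one for $\tilde\phi'$.
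Thus $\tilde\phi'(t+h)=G_{1}/G_{2}$, where $G_{1},G_{2}$ are Laurent polynomials in $t+h$ with at most $k'$ terms, and $G_{2}=1+O(2^{-j})$ on $E$.
Multiplying $u'$ by $BG_{2}$ we obtain
\[
ct^{n}B+(AG_{2}-BG_{1})=O(\eta^{-1}+2^{-j}\abs{ct^{n}})=O(\eta^{-1}2^{-j}\abs{ct^{n}})\quad\text{on }E.
\]
Expanded in powers of $t+h$, the function $G=(AG_{2}-BG_{1})/c$ has at most $m(D)$ terms.
Lemma~\ref{lem:relative} gives $\eta^{C}\lesssim\eta^{-1}2^{-j}$, which is false for small $\gamma$ and large $j$.
Again Lemma~\ref{lem:rolle}(iii) gives \eqref{eq:TT}.
\end{proof}

\section{Proofs of the main results}
\begin{proof}[Proof of Theorem~\ref{thm:var}]
Let $\calC$ be the operator associated to the translation invariant system $\Phi_{D_{*}}$.
Since $7J_{\sigma}(x)\subset x+[-2^{\sigma+2},2^{\sigma+2})^{d}$, Proposition~\ref{prop:scales} gives
\begin{equation}\label{eq:final}
\sup_{\theta\in\Theta}V\big(T_{s}(\theta(\cdot-x)f)(x)\big)\lesssim Mf(x)+\calC f(x)+\sum_{j\geq j_{0}}S_{j}f(x).
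\end{equation}
We conclude by Theorem~\ref{thm:regular}, Lemma~\ref{lem:system}, and Proposition~\ref{prop:singular}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The $L^{p}$ estimates are the case $\rho=\infty$ of Theorem~\ref{thm:var}.
In \eqref{eq:endpoint} we may assume that $F$ is bounded.
Lemma~\ref{lem:tree} with $q=3\log(e/r)$ and Chebyshev's inequality give $\abs{\{Y_{t}>Cr\log(e/r)\}}\leq r^{3}\abs{I}$.
By \eqref{eq:count} and \eqref{eq:pointwise}, outside a set of measure $O(\abs{F})$ we have $\calC f\lesssim Mf\log(e/Mf)$.
There \eqref{eq:final} gives, for every $L\geq j_{0}$,
\[
C_{K,\Theta}f\lesssim Mf\log(e/Mf)+L\,Mf+\sum_{j>L}S_{j}f.
\]
Choose $L=C\log(1/\lambda)$ so that the last sum has $L^{2}$ norm $O(\lambda\abs{F}^{1/2})$.
Chebyshev's inequality and the weak type $(1,1)$ of $M$ now imply \eqref{eq:endpoint}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:odd}]
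If $\Omega$ is odd, then we use the method of rotations. The integral in \eqref{eq:C} equals
\[
\frac12\int_{S^{d-1}}\Omega(\omega)\int_{R_{1}\leq\abs{v}\leq R_{2}}\theta(v\omega)f(x+v\omega)\frac{\dif v}{v}\dif\omega.
\]
For almost every $\omega$ the function $v\mapsto\theta(v\omega)$ belongs to the one-dimensional class $\calR_{k}$.
The estimate follows from case (R) of Theorem~\ref{thm:main} and Minkowski's inequality.

If $\Omega$ is not odd, then by density there is a real homogeneous polynomial $H$ of even degree $2n$ with $\int_{S^{d-1}}\Omega H\neq0$.
The function $\kappa(\lambda)=\int_{S^{d-1}}\Omega\,e(\lambda H)$ has $\kappa'(0)\neq0$, so $\kappa(\lambda)\neq0$ for some real $\lambda$.
Let $\theta(t)=e(\lambda H(t)/\abs{t}^{2n})$ and $f=\one_{\{\abs{y}\leq2\}}$.
For $\abs{x}\leq1$ and $R_{2}=1$ the integral in \eqref{eq:C} equals $\kappa(\lambda)\log(1/R_{1})$, which is unbounded.
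\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Call a dyadic cube $J$ bad if $\sup_{7J}Q^{2}>2\inf_{7J}Q^{2}$. Ancestors of bad cubes are bad.
If $J$ is not bad, then $P/Q\in\Phi_{2D}(7J)$.
Hence the operator in question is bounded by a constant times
\[
Mf+\calC f+\sum_{J\text{ bad}}\langle\abs{f}\rangle_{3J}\one_{J},
\]
where $\calC$ is associated to $\Phi_{2D}$.
If $J\subset I$ is bad and $\ell(J)=2^{-l}\ell(I)$, then
$\sup_{J}\abs{Q}\lesssim\ell(J)\sup_{7J}\abs{\nabla Q}\lesssim2^{-l}\sup_{I}\abs{Q}$.
By \eqref{eq:sublevel} it follows that $\sum_{J\subset I\text{ bad}}\abs{J}\lesssim_{D}\abs{I}$ for every dyadic cube $I$.
Carleson's embedding lemma gives
\[
\sum_{J\text{ bad}}\langle\abs{f}\rangle_{3J}\int_{J}\abs{g}\lesssim\sum_{J\text{ bad}}\abs{J}\inf_{J}(Mf\,Mg)\lesssim\int Mf\,Mg\lesssim\norm{f}_{p}\norm{g}_{p'},
\]
and Theorem~\ref{thm:regular} completes the proof.
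\end{proof}

\end{document}
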